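\documentclass{article}
\usepackage[margin=0.95in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Volume inequalities for zonoids are undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every fixed $d\geq 3$, no algorithm decides whether a given quadratic inequality between volumes of Minkowski sums, such as
\[
|A||A+B+C|\leq |A+B||A+C|,
\]
holds for all zonoids in $\R^d$. The same is true for inequalities between two products of mixed volumes of Minkowski sums, and for convex bodies in place of zonoids. We also show that the mixed volumes of seven zonoids, or of seven convex bodies, in $\R^3$ form a set that is not semialgebraic. Hence the Heine--Shephard problem cannot be solved by finitely many polynomial inequalities. The dimension is optimal: in the plane the corresponding sets are semialgebraic and all polynomial inequalities are decidable.
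\end{abstract}

\section{Introduction}

A \emph{convex body} is a nonempty compact convex subset of $\R^d$, possibly of lower dimension. Finite Minkowski sums of segments are \emph{zonotopes}, and their Hausdorff limits are \emph{zonoids}. We write $|\cdot|$ for volume and $V$ for mixed volume, and refer to \cite{Sch} for their standard properties. Fradelizi, Madiman and Zvavitch \cite{FMZ} conjectured that all zonoids satisfy
\begin{align}\label{eq:logsub}
|A||A+B+C|\leq |A+B||A+C|.
\end{align}
This is true for $d\leq 3$ \cite{FMMZ}. It was refuted for $d\geq4$ by Skorupinski \cite{Sko}, through a search among 2-modular matrices, and independently in \cite{FHMNWZ}.

The failure of \eqref{eq:logsub} raises the question of which inequalities do hold. Averkov, von Dichter and Soprunov \cite{ADS} found a valid inequality of a similar type, and placed the question within the \emph{Heine--Shephard problem}: describe all relations between the mixed volumes of $\ell$ bodies in $\R^d$. Heine \cite{Hei} solved this problem for three planar convex bodies. Shephard \cite{She} solved it for two bodies in any dimension, and showed that the classical inequalities are incomplete in general. Further inequalities continue to be found \cite{AS,HMWX}. As far as we know, it was open whether finitely many polynomial inequalities suffice for each $d$ and $\ell$.

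\subsection{Results of this paper}

For convex bodies $A_1,\dots,A_\ell$ and $I\subseteq[\ell]$ put $A_I=\sum_{i\in I}A_i$. We consider two kinds of inequalities, and \eqref{eq:logsub} belongs to both.
\begin{itemize}
\item A \emph{quadratic inequality} states that a given quadratic form with integer coefficients is nonnegative at the vector $(|A_I|)_{I\subseteq[\ell]}$.
\item A \emph{product inequality} states that one product of mixed volumes is at most another. The arguments of these mixed volumes are Minkowski sums of the $A_i$, with repetitions allowed.
\end{itemize}
Our main result (Theorem~\ref{thm:main}) is that for every $d\geq3$ there is a fixed $\ell$ for which the validity of either kind of inequality is undecidable. This holds for zonoids and for convex bodies. In particular, no computable function bounds the number of generators, or the subdeterminants, needed in a counterexample (Corollary~\ref{cor:main}).

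The second result (Theorem~\ref{thm:semi}) is that the mixed volumes of $d+4$ zonoids, or of $d+4$ convex bodies, form a set that is not semialgebraic when $d\geq3$. That is, the set is not a finite Boolean combination of polynomial equations and inequalities with real coefficients. In this sense the Heine--Shephard problem has a negative answer. In the plane, on the other hand, the set is semialgebraic for every $\ell$ and all polynomial inequalities are decidable (Proposition~\ref{prop:plane}). The closest earlier result is due to Averkov and Soprunov \cite{AS}: the mixed areas $(V(A_i,A_j))_{i<j}$, without the areas themselves, form a set with semialgebraic closure.

We do not settle the decidability of product inequalities in which every factor is an ordinary volume.

\paragraph{How the construction works}
Let $T(x_1,x_2)=(x_1,x_2+x_1)$. For an integer $n\geq0$, the zonotope $X=\sum_{j=0}^{n-1}[0,(1,j)]$ satisfies
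\[
TX+[0,(1,0)]=X+[0,(1,y)]
\]
with $y=n$. Conversely, a telescoping sum shows that every planar convex body satisfying such an equation has integer horizontal width. Mixed areas can express that two bodies are equal, but in the plane they give no access to $T$. In $\R^3$, however, the shear $T$ is a composition of two parallel projections, and mixed volumes see projections. We can therefore encode the integers, and with them Hilbert's tenth problem. The plan of forcing integrality and then penalizing near-solutions is the one used by Hatami and Norin \cite{HN} for graph homomorphism densities, and our multiplication step is a von Staudt construction. For a hardness result of a different kind, concerning equality in the Alexandrov--Fenchel inequality for given polytopes, see Chan and Pak \cite{CP}.

\section{Planar bodies}

In this section we express area through monotone functions of one variable. This settles the planar case and provides the identity behind the later construction.

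Translate a convex body $X\subset\R^2$ so that
\[
X=\{0\leq x_1\leq w,\ -g(x_1)\leq x_2\leq f(x_1)\}
\]
with $f,g$ concave. Let $p=f(0)+g(0)$ and $q=f(w)+g(w)$ be the lengths of its two vertical faces. Let $F_X(t)$ and $G_X(t)$ be the first coordinates of the points of $X$ that maximize $tx_1+x_2$ and $tx_1-x_2$, respectively. These functions are defined for all but countably many $t\in\R$ and increase from $0$ to $w$. All of $w,p,q,F_X,G_X$ are additive under Minkowski addition. If $H$ is the height of $X$, comparing the maximizer with points on the lines $x_1=w$ and $x_1=0$ gives
\begin{align}\label{eq:tail}
w-F_X(t)\leq H/t,\qquad F_X(-t)\leq H/t\qquad(t>0).
\end{align}

\begin{lemma}\label{lem:area}
With $F=F_X$ and $G=G_X$ we have
\begin{align}
2|X|&=w(p+q)+\int_\R F(w-F)\,dt+\int_\R G(w-G)\,dt,\label{eq:area}\\
p-q&=\int_\R (w\one_{t>0}-F)\,dt+\int_\R (w\one_{t>0}-G)\,dt.\label{eq:close}
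\end{align}
If $X$ and $Y$ have the same horizontal width, then
\begin{align}\label{eq:hodge}
|X+Y|-2|X|-2|Y|=\frac12\int_\R(F_X-F_Y)^2\,dt+\frac12\int_\R(G_X-G_Y)^2\,dt.
\end{align}
\end{lemma}

\begin{proof}
The monotone functions $F$ and $-f'$ are inverse to each other, so $-f'(x)=\int_\R(\one_{F(t)<x}-\one_{t<0})\,dt$ for almost every $x$. Since $f'$ is integrable, Fubini's theorem gives $f(0)-f(w)=\int_\R(w\one_{t>0}-F)\,dt$ and
\[
\int_0^w f\,dx-\frac w2\bigl(f(0)+f(w)\bigr)=\int_0^w\Bigl(x-\frac w2\Bigr)\bigl(-f'(x)\bigr)\,dx=\frac12\int_\R F(w-F)\,dt.
\]
Adding the same identities for $g$ proves \eqref{eq:area} and \eqref{eq:close}. Applying \eqref{eq:area} to $X$, $Y$ and $X+Y$ gives \eqref{eq:hodge}.
\end{proof}

\begin{proposition}\label{prop:plane}
For any $\ell$ convex bodies in $\R^2$ there are $\ell$ polygons, each with at most $4(\ell^2+\ell+1)$ edges, that have the same areas and mixed areas. If the bodies are zonoids, the polygons can be chosen to be zonotopes. Hence, for both classes, the set of vectors $(V(A_i,A_j))_{i\leq j}$ is semialgebraic, and it is decidable whether a given integer polynomial is nonnegative on it.
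\end{proposition}

\begin{proof}
Let $w_i,p_i,q_i,F_i,G_i$ be the data of the $i$-th body. Apply \eqref{eq:area} to nonnegative combinations of the bodies. It shows that the mixed areas are determined by the $w_i,p_i,q_i$ and by the integrals of $F_i(w_j-F_j)$ and $G_i(w_j-G_j)$.

On $(0,\infty)$ consider the $\ell^2+\ell$ integrable functions $F_i(w_j-F_j)$ and $w_j-F_j$. The integral of a vector-valued function lies in the convex cone generated by its values. By Carath\'eodory's theorem, all these integrals are therefore reproduced by a weighted sum over points $0<t_1<\dots<t_N$, with weights $\alpha_k>0$ and $N\leq\ell^2+\ell$. Let $\tilde F_i$ take the values $F_i(t_1),\dots,F_i(t_N)$ on consecutive intervals of lengths $\alpha_1,\dots,\alpha_N$ starting at $0$, and the value $w_i$ afterwards. Proceed symmetrically on $(-\infty,0)$, using $F_j$ in place of $w_j-F_j$ in the second group of functions. Then $\tilde F_i$ is an increasing step function with at most $2(\ell^2+\ell)+1$ jumps. Construct $\tilde G_i$ in the same way.

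The new data still satisfy \eqref{eq:close}. They therefore define piecewise linear concave functions $\tilde f_i,\tilde g_i$ whose sum equals $p_i\geq0$ at $0$ and $q_i\geq0$ at $w_i$, and hence a polygon. These polygons have the required mixed areas. For zonoids we have $p_i=q_i$ and $G_i(t)=w_i-F_i(-t)$, so we can take $\tilde G_i(t)=w_i-\tilde F_i(-t)$. The polygons are then centrally symmetric, and hence zonotopes.

Tuples of polygons with a bounded number of edges, and their mixed areas, are described by an explicit first-order formula over $\R$. The last assertion thus follows from the Tarski--Seidenberg theorem \cite{BPR}.
\end{proof}

\section{Sheared zonotopes}\label{sec:shear}

From now on $d\geq3$ is fixed. We write down linear equations between mixed volumes that force one particular mixed volume to be an integer, and we show that this is stable.

Given convex bodies $E_1,\dots,E_d,S$, put $E=E_1+\dots+E_d$ and
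\begin{align*}
\Delta&=d!\,V(E_1,\dots,E_d), & w_j(X)&=d!\,V\bigl(X,(E_i)_{i\neq j}\bigr),\\
a_{jk}(X)&=\tfrac{d!}{2}\,V\bigl(X,X,(E_i)_{i\neq j,k}\bigr), & a'(X)&=\tfrac{d!}{2}\,V(X,X,S,E_4,\dots,E_d).
\end{align*}
For $a\in\{a_{12},a'\}$ let $\psi_a(X,Y)=a(X+Y)-2a(X)-2a(Y)$.

Suppose that $E_i=[0,e_i]$ and $S=[0,e_3-\sigma e_2]$ with $\sigma=\pm1$. Then $\Delta=1$, the number $w_j(X)$ is the width of $X$ in the coordinate $x_j$, and $a_{jk}(X)$ is the area of its projection onto the $(x_j,x_k)$-plane. Moreover, $a_{12}(X)$ and $a'(X)$ are the areas of $\pi X$ and $\pi'X$, where
\[
\pi(x)=(x_1,x_2),\qquad \pi'(x)=(x_1,x_2+\sigma x_3).
\]
The following equations are designed to force this situation:
\begin{align}\label{eq:frame}
|E|=\Delta,\qquad w_2(S)=\Delta,\qquad w_3(S)=\Delta,\qquad w_j(S)=0\ \ (j\neq2,3),\qquad a_{23}(S)=0.
\end{align}
A \emph{counter} is a triple of further bodies $K,L,W$ subject to
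\begin{gather}
w_3(L)=0,\qquad w_1(W)=\Delta,\qquad w_3(W)=\Delta,\qquad a_{13}(K+W)=0,\qquad a'(W)=0,\label{eq:flat}\\
w_1(K)=w_1(L),\qquad \psi_{a_{12}}(K,L)=0,\qquad \psi_{a'}(K+E_1,L+W)=0.\label{eq:equal}
\end{gather}
For every integer $n\geq0$, these equations have the solution $E_i=[0,e_i]$, $S=[0,e_3-e_2]$,
\begin{align}\label{eq:witness}
K=\sum_{j=0}^{n-1}[0,e_1+je_2+e_3],\qquad L=\sum_{j=0}^{n-1}[0,e_1+je_2],\qquad W=[0,e_1+(n-1)e_2+e_3],
\end{align}
in which $w_1(K)=n$. Indeed, $\pi K=\pi L$, and both $\pi'(K+E_1)$ and $\pi'(L+W)$ equal $\sum_{j=0}^n[0,(1,j)]$.

The equations also have a \emph{volume version}, which uses only volumes of sums of distinct bodies. By polarization, $\Delta$ and the values of $w_j$ above already are integer combinations of such volumes. We replace $a_{jk}(X)$ by
\[
\sum_{J\subseteq[d]\setminus\{j,k\}}(-1)^{d-|J|}\Bigl|X+\sum_{i\in J}E_i\Bigr|,
\]
and $a'(X)$ by the analogous alternating sum over $S,E_4,\dots,E_d$. These sums equal $a_{jk}(X)$ and $a'(X)$ whenever the bodies they range over are segments. Our arguments evaluate $a_{jk}$ and $a'$ only in that situation, so they apply to both versions.

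Now fix a finite system of such linear equations that contains \eqref{eq:frame}, possibly involving more bodies. The \emph{defect} of an equation is the absolute difference of its two sides. For arbitrary convex bodies with $\Delta>0$, let $Q$ be the sum of all the bodies and put
\[
M=\frac{|Q|}{\Delta}\geq1,\qquad \eps=\frac{\text{sum of all defects}}{\Delta}.
\]
Both numbers are invariant under invertible linear maps and under translations of the individual bodies. Assume that $\eps\leq1$. We call a quantity \emph{negligible} if its absolute value is at most $CM^C\eps^{1/C}$, where $C$ depends only on the system. Sums and roots of negligible quantities are negligible, and so are their products with powers of $M$. When we modify the bodies below, $M$ and $\eps$ keep their original values.

\begin{lemma}\label{lem:frame}
After a linear map and translations, every body has diameter $O(M)$, the number $\Delta-1$ is negligible, and $E_i$ and $S$ are at negligible Hausdorff distance from $[0,e_i]$ and $[0,e_3-\sigma e_2]$ for some $\sigma=\pm1$.
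\end{lemma}

\begin{proof}
Let $\delta$ be the maximum of $|\det(u_1,\dots,u_d)|$ over $u_i\in E_i-E_i$. Monotonicity of mixed volumes gives $\delta\leq\Delta$. For the converse, choose in $E_i-E_i$ a basis of its span with maximal determinant. By Cramer's rule, $E_i$ lies in a translate of the parallelotope generated by this basis. Monotonicity and multilinearity then give $\Delta\leq d^d\delta$.

Apply the linear map that sends a maximizing tuple to $e_1,\dots,e_d$, and translate so that $[0,e_i]\subseteq E_i$. Now $1\leq\Delta\leq d^d$. Let $u\in E_i-E_i$. Its $i$-th coordinate has absolute value at most $1$, by maximality. Since $E_i$ contains a translate of $\frac12([0,e_i]+[0,u])$, its $j$-th coordinate $u_j$ for $j\neq i$ satisfies
\[
\tfrac14|u_j|\leq\Bigl|\sum_{k\neq j}E_k\Bigr|\leq|E|-\Delta\leq\eps\Delta.
\]
Hence $E_i$ is within distance $O(\eps)$ of $[0,e_i]$. Any other body $X$ has width at most $|X+\sum_{i\neq j}[0,e_i]|\leq M\Delta$ in the coordinate $x_j$. This bounds the diameters.

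On convex bodies of diameter at most $R$, volume is Lipschitz in the Hausdorff metric with constant $O(R^{d-1})$. So moving the bodies by a negligible distance changes all volumes and mixed volumes negligibly. In particular $\Delta-1$ is negligible, and after replacing $E_i$ by $[0,e_i]$ all defects are still negligible.

A planar convex body of area $\alpha$ lies within distance $\sqrt{2\alpha}$ of any of its longest chords. Therefore
\begin{align}\label{eq:thin}
\text{a planar convex body of negligible area is negligibly close to a segment.}
\end{align}
Apply this to the projection of $S$ onto the $(x_2,x_3)$-plane. The width equations in \eqref{eq:frame} then give the claim about $S$.
\end{proof}

\begin{proposition}\label{prop:count}
If the system contains a counter $K,L,W$, then there is an integer $n\geq0$ for which $w_1(K)/\Delta-n$ is negligible.
\end{proposition}

\begin{proof}
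By Lemma~\ref{lem:frame} we may replace $E_i$ and $S$ by $[0,e_i]$ and $[0,e_3-\sigma e_2]$. All defects remain negligible.

We first use \eqref{eq:flat}. After a translation and a negligible change, $x_3=0$ on $L$. By \eqref{eq:thin}, the projection of $W$ onto the $(x_1,x_3)$-plane is negligibly close to a translate of $[0,(1,\tau)]$ for some $\tau=\pm1$. Adding this segment to the projection of $K$ increases the area by the width of $x_3-\tau x_1$ on $K$. Since $a_{13}(K+W)$ is negligible, so is this width. After a translation and a negligible change we thus have $x_3=\tau x_1$ on $K$. Again by \eqref{eq:thin}, $\pi'W$ is negligibly close to a translate of $I_y=[0,(1,y)]$ for some $y\in\R$.

Put $X=\pi K$, $Y=\pi L$ and $\theta=\sigma\tau$. Then
\[
\pi'L=Y,\qquad \pi'K=TX,\qquad\text{where } T(x_1,x_2)=(x_1,x_2+\theta x_1).
\]
By adding a horizontal segment of negligible length to $X$ or $Y$, we can give them the same horizontal width $w\geq0$. This $w$ differs negligibly from the original value of $w_1(K)/\Delta$.

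Apply \eqref{eq:hodge} to the pairs $(X,Y)$ and $(TX+I_0,Y+I_y)$. By \eqref{eq:equal}, the functions
\[
F_X-F_Y\qquad\text{and}\qquad F_{TX}+F_{I_0}-F_Y-F_{I_y}
\]
have negligible norm in $L^2(\R)$. We have $F_{TX}(t)=F_X(t+\theta)$, and $F_{I_0}$ and $F_{I_y}$ take values in $\{0,1\}$. For either sign of $\theta$ it follows that, for almost every $t$,
\[
F_X(t+1)-F_X(t)\in r(t)+\Z,
\]
where $\|r\|_2\leq CM^C\eps^{1/C}$. Let $N\geq2$ be an integer and $t\in(0,1)$. Summing over the points $t+j$ with $-N\leq j<N$ gives
\[
F_X(t+N)-F_X(t-N)\in\sum_{j=-N}^{N-1}r(t+j)+\Z.
\]
By \eqref{eq:tail}, the left side is within $2H/(N-1)$ of $w$, where the height $H$ of $X$ is bounded by a polynomial in $M$. Averaging over $t$ and using Cauchy--Schwarz, we obtain
\[
\operatorname{dist}(w,\Z)\leq\frac{2H}{N-1}+\int_{-N}^N|r|\,dt\leq\frac{2H}{N-1}+\sqrt{2N}\,\|r\|_2.
\]
For $N=2+\lfloor\eps^{-1/C}\rfloor$ both terms are negligible. If $\eps=0$, let $N\to\infty$ instead.
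\end{proof}

A single counter involves $d+4$ bodies and already answers the Heine--Shephard question. We call a zonotope \emph{integral} if it is generated by integer vectors.

\begin{theorem}\label{thm:semi}
Let $d\geq3$ and $\ell\geq d+4$, and let $\mathcal C$ be any class of convex bodies in $\R^d$ that contains the integral zonotopes. As $A_1,\dots,A_\ell$ range over $\mathcal C$, neither the vectors $(|A_I|)_{I\subseteq[\ell]}$ nor the vectors of all mixed volumes $V(A_{i_1},\dots,A_{i_d})$ form a semialgebraic set. The closures of these two sets are not semialgebraic either.
\end{theorem}

\begin{proof}
Name $d+4$ of the bodies $E_1,\dots,E_d,S,K,L,W$, and take the volume version of \eqref{eq:frame}--\eqref{eq:equal}. These are linear equations in the coordinates of any of the four sets. Intersect that set with these equations and with $\Delta=1$, and take the image under the linear function $w_1(K)$.

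By \eqref{eq:witness}, the image contains all nonnegative integers. Every point of the intersection is a limit of configurations with $\eps\to0$ and $M$ bounded, so by Proposition~\ref{prop:count} the image contains nothing else. An infinite discrete subset of $\R$ is not semialgebraic. By the Tarski--Seidenberg theorem, the original set is not semialgebraic either.
\end{proof}

\section{Undecidable inequalities}

We use the negative solution of Hilbert's tenth problem by Davis, Putnam, Robinson and Matiyasevich \cite{Dav} in the following form. There is a polynomial with integer coefficients
\[
D(m,x_1,\dots,x_r)=\sum_\nu c_\nu(m)\,x^\nu
\]
such that the set of positive integers $m$ for which $D(m,\cdot)$ has a zero in $\Z_{\geq0}^r$ is not computable. We fix $D$ and call these values of $m$ \emph{solvable}.

Start with \eqref{eq:frame} and $r$ counters $K_i,L_i,W_i$. To multiply, suppose that a body $Y$ is already present. Introduce two new bodies $U,U'$ with the equations
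\begin{align}\label{eq:mult}
w_1(U)=\Delta,\qquad w_2(U)=w_2(Y),\qquad w_1(U')=w_1(K_i),\qquad a_{12}(U+U')=0.
\end{align}
Normalize as in Lemma~\ref{lem:frame}. By \eqref{eq:thin}, $\pi U$ and $\pi U'$ are negligibly close to segments, and the determinant of these two segments is negligible. Hence
\begin{align}\label{eq:prod}
\frac{w_2(U')}{\Delta}-\frac{w_1(K_i)}{\Delta}\cdot\frac{w_2(Y)}{\Delta}\quad\text{is negligible.}
\end{align}
If $E_j=[0,e_j]$ for all $j$, then \eqref{eq:mult} is solved exactly by $U=[0,e_1+w_2(Y)e_2]$ and $U'=w_1(K_i)U$.

Starting from $Y_0=E_2$ and repeating this step, we obtain a body $Y_\nu$ for each monomial $x^\nu$ of $D$. The system built so far does not depend on $m$, and we let $Q,M,\eps$ refer to it. Finally we add the equation
\begin{align}\label{eq:dioph}
\sum_\nu c_\nu(m)\,w_2(Y_\nu)=0,
\end{align}
and write $e$ for the sum of all defects, including that of \eqref{eq:dioph}.

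\begin{proposition}\label{prop:gap}
There are a positive integer $p$ and positive integers $B_m$, computable from $m$, such that the following holds for both versions of the equations.
\begin{enumerate}
\item If $m$ is solvable, then $e=0$ for some integral zonotopes with $E_i=[0,e_i]$ and $S=[0,e_3-e_2]$.
\item If $m$ is not solvable, then all convex bodies with $|Q|>0$ satisfy
\begin{align}\label{eq:gap}
\left(\frac{\Delta}{|Q|}\right)^p\leq B_m\,\frac{e}{|Q|}.
\end{align}
\end{enumerate}
\end{proposition}

\begin{proof}
For the first claim, insert a zero of $D(m,\cdot)$ into \eqref{eq:witness} and solve \eqref{eq:mult} as above.

For the second we may assume that $\Delta>0$. Suppose that $e<\Delta/2$, so that $\eps\leq1$. By Proposition~\ref{prop:count} and \eqref{eq:prod}, there is $n\in\Z_{\geq0}^r$ with
\[
|w_2(Y_\nu)/\Delta-n^\nu|\leq CM^C\eps^{1/C}
\]
for every monomial of $D$. Here $C$ is a positive integer independent of $m$. Put $s_m=1+\sum_\nu|c_\nu(m)|$. Since $m$ is not solvable,
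\[
1\leq|D(m,n)|\leq\tfrac12+s_mCM^C\eps^{1/C}.
\]
Thus $e/\Delta\geq\eps\geq(2Cs_m)^{-C}M^{-C^2}$. The resulting bound on $e/\Delta$ also holds when $e\geq\Delta/2$. This is \eqref{eq:gap} with $p=C^2+1$ and $B_m=(2Cs_m)^C$.
\end{proof}

It remains to turn \eqref{eq:gap} into an inequality of each of the two required shapes.

\begin{theorem}\label{thm:main}
For every $d\geq3$ there is an $\ell$ with the following property. From a positive integer $m$ one can compute a quadratic inequality and a product inequality in $\ell$ bodies in $\R^d$ such that:
\begin{itemize}
\item if $m$ is not solvable, both hold for all convex bodies;
\item if $m$ is solvable, each fails for some integral zonotopes.
\end{itemize}
Consequently, for either kind of inequality, no algorithm decides whether a given inequality holds for all zonoids in $\R^d$, or whether it holds for all convex bodies in $\R^d$.
\end{theorem}

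\begin{proof}
\emph{The quadratic inequality.} We use the volume version of the equations. Fix $k$ with $2^k\geq p$ and introduce further bodies $Z_1,\dots,Z_k$, which are not included in $Q$. Put $z_0=\Delta$ and $z_j=|Z_j|$, and add the equations
\[
|Q+Z_j|-|Q|=z_{j-1}\qquad(1\leq j\leq k),
\]
whose defects we denote by $\kappa_j$. Let $\lambda_1,\dots,\lambda_N$ be the differences of the two sides of all the equations, old and new. They are integer combinations of volumes of sums of distinct bodies. Our quadratic inequality is
\begin{align}\label{eq:quad}
|Z_k|^2\leq N\,(B_m+2^k)^2\,\sum_{i=1}^N\lambda_i^2.
\end{align}

If $m$ is solvable, take the zonotopes from Proposition~\ref{prop:gap}. By the intermediate value theorem we can successively choose cubes $Z_j$ of positive size with $\kappa_j=0$. Then \eqref{eq:quad} fails. It still fails after the side lengths are approximated by rationals and all bodies are scaled to be integral.

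Suppose that $m$ is not solvable. The Brunn--Minkowski inequality gives
\[
z_{j-1}+\kappa_j\geq|Q+Z_j|-|Q|\geq\max\bigl(z_j,\ |Q|^{1-1/d}z_j^{1/d}\bigr).
\]
If $|Q|=0$, then $z_0=0$, and hence $z_k\leq\sum_j\kappa_j$. Otherwise scale so that $|Q|=1$. Then $z_j\leq\phi(z_{j-1}+\kappa_j)$, where $\phi(y)=\min(y,y^2)$ is increasing and $2$-Lipschitz on $[0,\infty)$. Iterating, and using $\Delta\leq1$ and \eqref{eq:gap}, we get
\[
z_k\leq\Delta^{2^k}+2^k\sum_j\kappa_j\leq B_me+2^k\sum_j\kappa_j.
\]
In both cases $z_k\leq(B_m+2^k)\sum_i|\lambda_i|$, and \eqref{eq:quad} follows by Cauchy--Schwarz.

\medskip
\emph{The product inequality.} We now use the mixed-volume version of \eqref{eq:frame}--\eqref{eq:equal}, \eqref{eq:mult} and \eqref{eq:dioph}. Note that $\Delta=w_j(E_j)$ and $0=w_j(\{0\})$. Moreover, \eqref{eq:dioph} becomes an equality of two widths once its negative terms are moved to the right. So every equation has one of the four forms below, where $a$ is some $a_{jk}$ or $a'$, and $a(\cdot,\cdot)$ is the corresponding bilinear mixed volume with $a(X,X)=a(X)$. To each equation we attach a ratio $\rho$:
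\[
\renewcommand{\arraystretch}{2.3}
\begin{array}{c|c|c}
\text{equation}&\rho&\text{defect}\\ \hline
|E|=\Delta&\dfrac{|E|}{\Delta}&=(\rho-1)\,\Delta\\
w_j(X)=w_j(Y)&\dfrac{w_j(X+Y+2E_j)^2}{w_j(2X+2E_j)\,w_j(2Y+2E_j)}&=\sqrt{(\rho-1)\,w_j(2X+2E_j)\,w_j(2Y+2E_j)}\\
a(X)=0&\dfrac{a(X+E)}{a(2X+E,E)}&=(\rho-1)\,a(2X+E,E)\\
\psi_a(X,Y)=0&\dfrac{a(X+Y+2E)^2}{a(2X+2E)\,a(2Y+2E)}&\leq(\sqrt\rho-1)\sqrt{a(2X+2E)\,a(2Y+2E)}
\end{array}
\]
Whenever the denominators are positive, each ratio is at least $1$ and the last column is correct. In the first three rows this follows from multilinearity. For the fourth, put $x=a(X+E)$, $y=a(Y+E)$ and $z=a(X+Y+2E)$. The Alexandrov--Fenchel inequality gives $z\geq(\sqrt x+\sqrt y)^2$, that is, $z-4\sqrt{xy}\geq(\sqrt x-\sqrt y)^2$. By bilinearity,
\[
\psi_a(X,Y)=z-2x-2y=(z-4\sqrt{xy})-2(\sqrt x-\sqrt y)^2.
\]
Hence $|\psi_a(X,Y)|\leq z-4\sqrt{xy}=4\sqrt{xy}\,(\sqrt\rho-1)$, as claimed.

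Let $R\geq1$ be the product of all these ratios. Every argument of a mixed volume in the table lies in a translate of a computable multiple of $Q$. So there is a positive integer $C_m$, computable from $m$, such that
\begin{align}\label{eq:eR}
e\leq C_m|Q|\sqrt{R-1}\qquad\text{whenever }R\leq2.
\end{align}

We also need a ratio that exceeds $1$ only very slightly. Put $n=2pd$ and
\[
t=\frac{V(Q,E,\dots,E)}{|E|}\geq1,\qquad 
\Gamma=\prod_{j=0}^nV(Q+jE,E,\dots,E)^{(-1)^{j+1}\binom nj}.
\]
The exponents sum to zero, so $\log\Gamma=\sum_j(-1)^{j+1}\binom nj\log(t+j)$. By the mean value theorem for finite differences, this equals $(n-1)!\,\xi^{-n}$ for some $\xi\in[t,t+n]$. Thus
\begin{align}\label{eq:gamma}
0<\log\Gamma\leq(n-1)!\,t^{-n}.
\end{align}
Let $N_m=2^{2p+1}(B_mC_m)^2$. Our product inequality is
\begin{align}\label{eq:binom}
\Gamma\leq R^{\,(n-1)!\,N_m},
\end{align}
with denominators cleared. The normalizing constants cancel in each ratio, except for the factor $d!$ in $\Delta$, which we absorb into the argument $E_1$.

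If $m$ is solvable, then for the zonotopes of Proposition~\ref{prop:gap} all denominators are positive and all ratios $\rho$ equal $1$. (In the fourth row, $X$ and $Y$ have the same projection.) Since $\Gamma>1$, inequality \eqref{eq:binom} fails.

Suppose that $m$ is not solvable. By continuity it suffices to treat full-dimensional bodies, for which all denominators are positive. If $R\leq2$, then $|E|\leq2\Delta$, and Minkowski's inequality $t^d\geq|Q|/|E|$ gives $\Delta/|Q|\geq1/(2t^d)$. Together with \eqref{eq:gap} and \eqref{eq:eR}, this yields
\[
\log R\geq\frac{R-1}{2}\geq\frac{(2t^d)^{-2p}}{2(B_mC_m)^2}=\frac{t^{-n}}{N_m}.
\]
The bound $\log R\geq t^{-n}/N_m$ also holds if $R>2$. Now \eqref{eq:binom} follows from \eqref{eq:gamma}.

In both constructions the number of bodies is independent of $m$. An algorithm for validity would therefore decide whether $m$ is solvable, which is impossible.
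\end{proof}

The theorem limits both ways of settling a conjecture like \eqref{eq:logsub}, by proof and by search. As in \cite{Sko}, an integer matrix with $d$ rows is \emph{$k$-modular} if all its $d\times d$ subdeterminants have absolute value at most $k$.

\begin{corollary}\label{cor:main}
Let $d\geq3$ and let $\ell$ be as in Theorem~\ref{thm:main}. The following statements hold for quadratic inequalities and for product inequalities in $\ell$ bodies.
\begin{itemize}
\item Every proof system whose theorems can be enumerated by an algorithm, and which proves only inequalities valid for zonoids, fails to prove some inequality that is valid for all convex bodies.
\item There is no computable function $N$ such that every inequality $P$ that fails for zonoids fails for zonotopes with at most $N(P)$ generators each.
\item There is no computable function $k$ such that every inequality $P$ that fails for integral zonotopes fails for zonotopes whose combined generator matrix is $k(P)$-modular.
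\end{itemize}
\end{corollary}

\begin{proof}
The solvable $m$ can be enumerated. A proof system that proved all inequalities valid for convex bodies would enumerate the other $m$ as well, and solvability would be decidable.

Validity for zonotopes with at most $N$ generators is a first-order sentence over $\R$, and is decidable by Tarski's theorem. A computable bound $N(P)$ would therefore contradict Theorem~\ref{thm:main}.

Finally, a counterexample to \eqref{eq:quad} or \eqref{eq:binom} has a generator matrix of rank $d$. By Cramer's rule, a $k$-modular matrix of rank $d$ has at most $(2k+1)^d$ distinct columns. Repeated generators of a zonotope can be merged into one, so a computable bound on $k$ would again make solvability decidable.
\end{proof}

\end{document}
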